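\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mb}{{\bm M}}
\newcommand{\Kb}{{\bm K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}

\title{Entanglement of purification: nonadditivity,\\ unbounded regularization and Gaussian uncomputability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
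\maketitle

\begin{abstract}
The entanglement of purification $E_P$ measures the total correlations of a bipartite quantum state. Its regularization is the entanglement needed to prepare the state with negligible communication, and the question whether $E_P$ is additive dates from its introduction in 2002. For states near a pure product state, we reduce $E_P$ to a minimization over orthogonal projections with an almost quadratic cost. We take the constant Euclidean Hessian of the quadratic part as a Riemannian metric and evaluate one Newton step in closed form. The result is a Max-Cut energy whose Boolean variables turn into $k\times k$ projections on $k$ copies of the state. This has three consequences. First, $E_P(\rho\otimes\rho)<2E_P(\rho)$ for a separable state on $\C^4\otimes\C^4$. Second, for every $q\ge2$ there is a separable state on $\C^5\otimes\C^5$ for which $q$ copies give a strictly lower rate than any smaller number, so the regularization cannot be truncated even in fixed dimension. Third, the regularized Gaussian entanglement of purification is not computable. All proofs are analytic.
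\end{abstract}

\section{Introduction}

Given a quantum state $\rho$ on $A\otimes B$, a unit vector $\Phi\in A\otimes B\otimes A'\otimes B'$ is called a \emph{purification} of $\rho$ if its marginal on $AB$ is $\rho$. Terhal, Horodecki, Leung and DiVincenzo~\cite{THLD} defined the \emph{entanglement of purification}
\begin{equation}\label{eq:EP}
E_P(\rho)=\inf_{\Phi}S(\Phi_{AA'}),
\end{equation}
where $S$ is the von Neumann entropy, $\Phi_{AA'}$ is the marginal on $AA'$, and $\Phi$ runs over the purifications with finite-dimensional $A'$ and $B'$. They proved that the regularization
\begin{equation}\label{eq:reg}
E_P^\infty(\rho)=\lim_{k\to\infty}\frac1kE_P(\rho^{\otimes k})=\inf_{k\ge1}\frac1kE_P(\rho^{\otimes k})
\end{equation}
is the rate of entanglement needed to prepare $\rho$ by local operations and a vanishing rate of communication. They left open whether $E_P$ is additive, in which case the limit in~\eqref{eq:reg} could be dropped.

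The quantity has since found other uses. Its regularization gives the optimal rate of visible compression of mixed states~\cite{Hay}, and $E_P$ is a proposed holographic dual of the entanglement wedge cross section~\cite{UT,NDHZS}. In free field theories one restricts~\eqref{eq:EP} to Gaussian purifications~\cite{BTU,WJEH}. The resulting quantity $E_P^G$ is defined by an optimization under a symplecticity constraint.

Additivity holds on special classes, such as states supported on the symmetric or the antisymmetric subspace~\cite{CW05}. The closest work on the general question is that of Chen and Winter~\cite{ChW}. They proved that $E_P^\infty-S$ is convex and found numerically that $E_P-S$ is not convex on two-qubit Werner states. Their argument rests on the numerical value of a nonconvex minimum. It is also asymptotic: with that value certified, it gives $E_P^\infty<E_P$, but not a violation on two copies, and it does not say whether some fixed number of copies always attains~\eqref{eq:reg}. For the entanglement of formation, the corresponding two-copy question was answered by Hastings~\cite{Has}. For channel capacities, the need for unboundedly many uses was established in~\cite{CEMOPS,ES}. We know of no result of either kind for $E_P$. Table~\ref{tab:results} gives an overview.

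\begin{table}[htbp]
\centering\small
\caption{Results on the additivity of the entanglement of purification}\label{tab:results}
\begin{tabular}{llll}
\toprule
 & States & Conclusion & Method\\
\midrule
\cite{CW05} & (anti)symmetric support & $E_P^\infty=E_P$ & entropy inequality\\
\cite{ChW} & Werner, $2\times2$ & $E_P^\infty<E_P$ & numerical\\
\midrule
Theorem~\ref{thm:two} & separable, $4\times4$ & violation on two copies & analytic\\
Theorem~\ref{thm:many} & separable, $5\times5$ & no fixed number of copies suffices & analytic\\
Theorem~\ref{thm:gauss} & separable, Gaussian & regularized $E_P^G$ is uncomputable & analytic\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Contribution}
Our tool has a counterpart in Riemannian optimization. Gao, Son and Stykel~\cite{GSS} equip the symplectic Stiefel manifold with metrics $\langle Z_1,\Mb Z_2\rangle$ whose weight is chosen to suit the cost; see also~\cite{MS}. When the cost has a constant Euclidean Hessian, they take that Hessian as the weight, and they make the Newton equation explicit in the resulting geometry. We use a similar metric to analyze a minimization problem by hand. None of their theorems is needed.

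We first identify this problem. For states at distance $O(\eps)$ from a pure product state, we determine $E_P$ up to $o(\eps)$. The coefficient of $\eps$ is a minimum over orthogonal projections, which decide whether an excitation of the purifying system goes to $A'$ or to $B'$. For a suitable choice of state, the cost is a small perturbation of a quadratic form with many minimizers. On one copy these are indexed by $n$ bits, and on $k$ copies by $n$ projections of size $k\times k$. In the Hessian metric, a single Newton step from the best of these points reaches the global minimum to leading order, uniformly in $k$. The decrease it achieves is a weighted cut function of the $n$ projections, and we are free to prescribe the weights.

Additivity thus becomes a comparison between bits and projections. A triangle gives a violation on two copies. Four projections with a scalar sum give states of fixed dimension that require any prescribed number of copies. For Gaussian purifications all our estimates are uniform in $k$, and the theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} then shows that the regularization of $E_P^G$ is uncomputable. By contrast, the Gaussian entanglement of formation was recently shown to be additive and to be given by a geodesically convex problem~\cite{GA}.

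Several ingredients have precedents. Our states are perturbations of the symmetric states of~\cite{CW05}. The singularity $\eps\ln(1/\eps)$ of the entropy was used for nonadditivity of coherent information in~\cite{Sid}. An antiferromagnetic coupling that appears at second order is the mechanism of superexchange~\cite{And}. Projections with a scalar sum were classified in~\cite{KRS} and used to force large dimension in~\cite{DPP}.

\paragraph{Organization}
Section~\ref{sec:geometry} solves the problem on projections and involves no quantum theory. Section~\ref{sec:dilute} connects that problem with $E_P$. The counterexamples are in section~\ref{sec:nonadd}, and Gaussian purifications are treated in section~\ref{sec:gauss}, with one longer proof deferred to Appendix~\ref{app}. Section~\ref{sec:concl} lists what remains open.

\paragraph{Notation}
Logarithms are natural. We write $\|\cdot\|$ and $\|\cdot\|_\F$ for the operator and Frobenius norms, $\langle R,T\rangle=\tr(R^*T)$, and $P^\perp=I-P$. Projections are always orthogonal. On $k\times k$ matrices, $\tau=\frac1k\tr$. The function
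\[
\eta(x)=x-x\ln x,\qquad \eta(0)=0,
\]
is concave on $[0,\infty)$ and increasing on $[0,1]$. For $0<\eps<1$ we set $L=\ln(1/\eps)$, so that
\begin{equation}\label{eq:scaling}
\eta(\eps x)=\eps Lx+\eps\,\eta(x).
\end{equation}
We freely use the inequalities of Weyl and Ky Fan, and the convexity of $R\mapsto\tr\phi(R)$ for convex $\phi$; see~\cite{Bha}.

\section{Riemannian geometry under the Hessian metric}\label{sec:geometry}

Let $\Gr(N)$ be the set of all projections on $\C^N$, a disjoint union of Grassmann manifolds. For real symmetric $N\times N$ matrices $D\succ0$ and $H$, we consider
\begin{equation}\label{eq:m}
m(D,H)=\min_{P\in\Gr(N)}f(P),\qquad f(P)=\tr\eta(D_P)+\tr(HP),
\end{equation}
where $D_P=PDP+P^\perp DP^\perp$. The aim of this section is to evaluate $m(D\otimes I_k,H\otimes I_k)$ for a family of pairs $(D,H)$, with an error per copy that does not depend on $k$.

\subsection{The manifold of projections}

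The tangent space at $Q\in\Gr(N)$ consists of the Hermitian matrices that anticommute with $2Q-I$. The orthogonal projection onto it is
\[
\calP_Q(R)=QRQ^\perp+Q^\perp RQ .
\]
We need a bound on the normal component of a chord, and a retraction.

\begin{lemma}\label{lem:chord}
Let $Q\in\Gr(N)$.
\begin{enumerate}
\item[(i)] For $P\in\Gr(N)$ and Hermitian $R$, we have $|\langle R-\calP_Q(R),P-Q\rangle|\le\|R\|\,\|P-Q\|_\F^2$.
\item[(ii)] If $T$ is tangent at $Q$ and $\|T\|\le\frac12$, then $Q+T+\Delta\in\Gr(N)$ for some $\Delta$ with $\|\Delta\|\le2\|T\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $T=P-Q$. The identity $P^2=P$ reads $T^2=T-QT-TQ$. Hence $QTQ=-QT^2Q$ and $Q^\perp TQ^\perp=Q^\perp T^2Q^\perp$. The matrix $T-\calP_Q(T)$ is the sum of these two, so its trace norm is $\tr T^2$. It remains to note that $\langle R-\calP_Q(R),T\rangle=\langle R,T-\calP_Q(T)\rangle$.

(ii) Take $\Delta=(Q-\frac12I)\big((I-4T^2)^{1/2}-I\big)$. Then
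\[
2(Q+T+\Delta)-I=(2Q-I)(I-4T^2)^{1/2}+2T .
\]
This matrix is Hermitian and squares to $I$, because $T$ anticommutes with $2Q-I$. The norm bound follows from $1-\sqrt{1-x}\le x$ on $[0,1]$.
\end{proof}

When $D$ is close to the identity, the entropy term in~\eqref{eq:m} is nearly quadratic on the whole manifold.

\begin{lemma}\label{lem:quad}
If $I\preceq D\preceq(1+\theta)I$, then every $P\in\Gr(N)$ satisfies
\[
\frac{1}{2(1+\theta)}\|[D,P]\|_\F^2\le\tr\eta(D_P)-\tr\eta(D)\le\frac12\|[D,P]\|_\F^2 .
\]
\end{lemma}
\begin{proof}
We have $D_P=\frac12(D+UDU)$ with the unitary $U=2P-I$. Therefore $\tr\phi(D_P)\le\tr\phi(D)$ whenever $\phi$ is convex on $[1,1+\theta]$. Since $\eta''(x)=-1/x$, this applies to $\eta(x)+x^2/2$ and to $-\eta(x)-x^2/(2+2\theta)$. Both bounds now follow from $\tr D^2-\tr D_P^2=2\|PDP^\perp\|_\F^2=\|[D,P]\|_\F^2$.
\end{proof}

\subsection{Weighted Euclidean metric}

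Let $N=nk$, and view matrices as $n\times n$ arrays of $k\times k$ blocks. Put $\Lambda=\diag(1,\dots,n)$. The function $\frac12\|[\Lambda\otimes I_k,P]\|_\F^2$ has the constant Euclidean Hessian $\Mb$ given by
\[
(\Mb R)_{ij}=(i-j)^2R_{ij}.
\]
As in~\cite{GSS}, we use it as a weight and set
\[
g_\Mb(R,T)=\langle R,\Mb T\rangle,\qquad \|R\|_\Mb^2=g_\Mb(R,R)=\|[\Lambda\otimes I_k,R]\|_\F^2 .
\]
The kernel of $\Mb$ consists of the block-diagonal matrices. Thus $\|P\|_\Mb$ vanishes exactly on the projections
\[
Q=\diag(Q_1,\dots,Q_n),\qquad Q_i\in\Gr(k).
\]
At such a point, $\calP_Q$ acts block by block and commutes with $\Mb$. The form $g_\Mb$ is an inner product on the tangent vectors with zero diagonal blocks, which are the directions transversal to the set of block-diagonal projections.

We now choose the linear part of the cost. An \emph{interaction} on $n$ sites consists of real numbers $v_i$ and of weights $w_{ij}=w_{ji}\ge0$ for $i\ne j$. Its \emph{energy} and its \emph{ground energy in dimension $k$} are
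\begin{equation}\label{eq:energy}
\calE(Q)=\sum_{i<j}w_{ij}\,\tau(Q_iQ_j)+\sum_iv_i\,\tau(Q_i),\qquad
e_k=\min_{Q_1,\dots,Q_n\in\Gr(k)}\calE(Q).
\end{equation}
Set
\[
u_i=v_i+\frac12\sum_{j\ne i}w_{ij},\qquad
\kappa=1+\max_i\Big(|u_i|+\sum_{j\ne i}|i-j|\sqrt{w_{ij}/2}\Big).
\]
For $0<\delta\le1/(10n\kappa)$, define real symmetric $n\times n$ matrices by
\begin{equation}\label{eq:data}
D=I+\delta\Lambda,\qquad H=\delta^2K,\qquad
K_{ii}=\delta^2u_i,\qquad K_{ij}=\delta\,|i-j|\sqrt{w_{ij}/2}\quad(i\ne j).
\end{equation}
We write $\Kb=K\otimes I_k$. The row sums of $K$ show that $\|\Kb\|\le\kappa\delta$.

\subsection{Newton step}

Consider the quadratic cost $\frac12\|P\|_\Mb^2+\langle\Kb,P\rangle$ at a block-diagonal projection $Q$. Its negative gradient with respect to $g_\Mb$ is the transversal tangent vector $T_Q$ that solves
\begin{equation}\label{eq:newton}
\Mb T_Q=-\calP_Q(\Kb).
\end{equation}
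This is the Newton equation without the curvature term of order $\delta$, which Lemma~\ref{lem:chord} will control.

\begin{proposition}\label{prop:newton}
The solution of~\eqref{eq:newton} has the blocks $(T_Q)_{ii}=0$ and
\[
(T_Q)_{ij}=-\frac{K_{ij}}{(i-j)^2}\big(Q_iQ_j^\perp+Q_i^\perp Q_j\big),\qquad i\ne j .
\]
It satisfies $\|T_Q\|\le\kappa\delta$ and $\|T_Q\|_\Mb^2=-\langle\Kb,T_Q\rangle\le nk\kappa^2\delta^2$. Moreover,
\begin{equation}\label{eq:decrement}
\langle\Kb,Q\rangle-\tfrac12\|T_Q\|_\Mb^2=k\delta^2\,\calE(Q).
\end{equation}
\end{proposition}
\begin{proof}
The block $(i,j)$ of $\calP_Q(\Kb)$ is $K_{ij}(Q_iQ_j^\perp+Q_i^\perp Q_j)$, which vanishes for $i=j$. This gives the formula. The matrix $T_Q$ is tangent, since it is the image under $\calP_Q$ of a Hermitian matrix. Next,
\[
Q_iQ_j^\perp+Q_i^\perp Q_j=(2Q_i-I)(Q_i-Q_j).
\]
This block has operator norm at most $1$ and squared Frobenius norm $\tr(Q_i+Q_j-2Q_iQ_j)$. Summing the block norms along rows gives $\|T_Q\|\le\kappa\delta$. By~\eqref{eq:newton}, $\|T_Q\|_\Mb^2=-\langle\Kb,T_Q\rangle\le nk\|\Kb\|\,\|T_Q\|$. Finally,
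\[
\|T_Q\|_\Mb^2=\delta^2\sum_{i<j}w_{ij}\tr(Q_i+Q_j-2Q_iQ_j),\qquad
\langle\Kb,Q\rangle=\delta^2\sum_iu_i\tr Q_i ,
\]
and~\eqref{eq:decrement} follows from the definition of $u_i$.
\end{proof}

For $k=1$, the number $Q_i+Q_j-2Q_iQ_j$ indicates whether the edge $ij$ is cut. The next theorem shows that the best Newton step determines the global minimum.

\begin{theorem}[Global minimum]\label{thm:min}
Let $D$ and $H$ be given by~\eqref{eq:data}. Then, for every $k\ge1$,
\[
\Big|\frac1k\,m(D\otimes I_k,H\otimes I_k)-\tr\eta(D)-\delta^4e_k\Big|\le5n^2\kappa^3\delta^5 .
\]
\end{theorem}
\begin{proof}
Let $f$ be the cost in~\eqref{eq:m} for $(D\otimes I_k,H\otimes I_k)$, and put $\hat f=\delta^{-2}(f-k\tr\eta(D))$. Lemma~\ref{lem:quad} gives
\begin{equation}\label{eq:sandwich}
\tfrac12(1-n\delta)\|P\|_\Mb^2+\langle\Kb,P\rangle\le\hat f(P)\le\tfrac12\|P\|_\Mb^2+\langle\Kb,P\rangle .
\end{equation}
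We have to show that $|\min\hat f-k\delta^2e_k|\le5kn^2\kappa^3\delta^3$.

For the upper bound, let $Q$ attain $e_k$. Lemma~\ref{lem:chord}(ii) provides a projection $P=Q+T_Q+\Delta$ with $\|\Delta\|\le2\kappa^2\delta^2$, and hence $\|\Delta\|_\Mb\le n\|\Delta\|_\F\le2n\sqrt{nk}\,\kappa^2\delta^2$. By~\eqref{eq:sandwich}, Proposition~\ref{prop:newton} and $n\kappa\delta\le\frac1{10}$,
\begin{align*}
\hat f(P)&\le k\delta^2e_k+\|T_Q\|_\Mb\|\Delta\|_\Mb+\tfrac12\|\Delta\|_\Mb^2+\langle\Kb,\Delta\rangle\\
&\le k\delta^2e_k+k\kappa^3\delta^3\big(2n^2+2n^3\kappa\delta+2n\big)
\le k\delta^2e_k+5kn^2\kappa^3\delta^3 .
\end{align*}

For the lower bound, let $P$ be any projection. Write $P=P_0+P_1$, where $P_0$ is the block-diagonal part. The eigenvalues $\lambda$ of $P_0$ lie in $[0,1]$, and $\tr P_0=\tr P=\|P\|_\F^2$ gives $\sum\lambda(1-\lambda)=\|P_1\|_\F^2$. Let $Q$ be the spectral projection of $P_0$ for the interval $(\frac12,1]$. It is block diagonal, and $\min(\lambda,1-\lambda)^2\le\lambda(1-\lambda)$ implies
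\[
\|P-Q\|_\F^2=\|P_0-Q\|_\F^2+\|P_1\|_\F^2\le2\|P_1\|_\F^2\le2\|P\|_\Mb^2 .
\]
From Lemma~\ref{lem:chord}(i), equation~\eqref{eq:newton} and $\Mb Q=0$, we get
\[
\langle\Kb,P-Q\rangle\ge-g_\Mb(T_Q,P)-2\kappa\delta\|P\|_\Mb^2 .
\]
Put $\theta=(n+4\kappa)\delta$, so that $\theta\le5n\kappa\delta\le\frac12$. Then~\eqref{eq:sandwich} yields
\begin{align*}
\hat f(P)&\ge\langle\Kb,Q\rangle-\|T_Q\|_\Mb\|P\|_\Mb+\tfrac12(1-\theta)\|P\|_\Mb^2
\ge\langle\Kb,Q\rangle-\frac{\|T_Q\|_\Mb^2}{2(1-\theta)}\\
&\ge k\delta^2\calE(Q)-\theta\|T_Q\|_\Mb^2
\ge k\delta^2e_k-5kn^2\kappa^3\delta^3 .\qedhere
\end{align*}
\end{proof}

\section{Entanglement of purification of dilute states}\label{sec:dilute}

We now describe states whose entanglement of purification is governed by~\eqref{eq:m}. Let $D\succ0$ and $H$ be real symmetric $N\times N$ matrices. For small $\eps>0$, the matrices
\[
X=D,\qquad Y=D+H/L
\]
are positive definite. Let $A$, $B$ and $C$ be fixed finite-dimensional spaces. Each is assumed to contain orthonormal vectors $\ket0,\ket1,\dots,\ket N$, and $N\times N$ matrices act on the span of $\ket1,\dots,\ket N$. A family of states $\rho_\eps$ on $A\otimes B$ is called \emph{dilute with data $(D,H)$} if it has purifications in $A\otimes B\otimes C$ of the form
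\begin{equation}\label{eq:dilute}
\psi_\eps=\ket{000}+\sqrt\eps\sum_{i=1}^N\phi_i\otimes\ket i+O(\eps),\qquad
\phi_i=X^{1/2}\ket i\otimes\ket0+\ket0\otimes Y^{1/2}\ket i .
\end{equation}
Such families exist, and the notion is stable under tensor powers.

\begin{proposition}\label{prop:states}
\begin{enumerate}
\item[(i)] The separable states on $\C^{N+1}\otimes\C^{N+1}$ given by
\begin{equation}\label{eq:state}
\rho_\eps\ \propto\ \sum_{i=1}^N\sum_{\omega^3=1}a_{i\omega}a_{i\omega}^*\otimes b_{i\omega}b_{i\omega}^*,
\end{equation}
where $a_{i\omega}=\ket0+\omega\sqrt{N\eps}\,X^{1/2}\ket i$ and $b_{i\omega}=\ket0+\omega\sqrt{N\eps}\,Y^{1/2}\ket i$, are dilute with data $(D,H)$.
\item[(ii)] If $\rho_\eps$ is dilute with data $(D,H)$ and $k$ is fixed, then $\rho_\eps^{\otimes k}$ is dilute with data $(D\otimes I_k,H\otimes I_k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Put $\chi_i=X^{1/2}\ket i\otimes Y^{1/2}\ket i$. Then $a_{i\omega}\otimes b_{i\omega}=\ket{00}+\omega\sqrt{N\eps}\,\phi_i+\omega^2N\eps\,\chi_i$. The sum over $\omega$ removes the cross terms, so
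\[
\rho_\eps\ \propto\ \ket{00}\bra{00}+\eps\sum_i\phi_i\phi_i^*+N\eps^2\sum_i\chi_i\chi_i^* .
\]
The right-hand side has trace $1+O(\eps)$. It is the marginal of
\[
\ket{000}+\sqrt\eps\sum_i\phi_i\otimes\ket i+\sqrt N\eps\sum_i\chi_i\otimes\ket{N+i}.
\]

(ii) Expand $\psi_\eps^{\otimes k}$. In each of the three systems, let $\ket{i,l}$ be the vector with $\ket i$ in copy $l$ and $\ket0$ in all other copies. The terms of order $\sqrt\eps$ then have the form~\eqref{eq:dilute} with $X\otimes I_k$ and $Y\otimes I_k$.
\end{proof}

\subsection{Entropy near a product vector}

For a rectangular matrix $Z$, put $\calS(Z)=\tr\eta(ZZ^*)$. The two lemmas below hold with constants independent of the size of $Z$. This matters because we place no bound on the dimensions of $A'$ and $B'$.

\begin{lemma}\label{lem:blocks}
Let $\Pi$ and $\Pi'$ be projections, and let $\|Z\|^2\le t\le \mathrm e^{-2}$. Then
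\begin{enumerate}
\item[(i)] $\calS(Z)\ge\calS(\Pi Z\Pi'^\perp)+\calS(\Pi^\perp Z\Pi')$;
\item[(ii)] $\calS(Z)\ge\calS(\Pi Z)+\ln(1/t)\,\|\Pi^\perp Z\|_\F^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The right-hand side is $\calS(Z_0)$ for $Z_0=\frac12\big(Z-(2\Pi-I)Z(2\Pi'-I)\big)$. Each Ky Fan norm of $Z_0$ is at most that of $Z$, so the singular values of $Z_0$ are weakly majorized by those of $Z$. The function $\sigma\mapsto\eta(\sigma^2)$ has derivatives $-4\sigma\ln\sigma$ and $-4\ln\sigma-4$. It is therefore increasing and convex on $[0,1/\mathrm e]$, and the claim follows.

(ii) The $j$-th singular value of $\Pi Z$ is at most that of $Z$, and $\eta'\ge\ln(1/t)$ on $(0,t]$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let a bipartite unit vector $\Phi$ be within distance $r$ of the product of the first basis vectors, and write its coefficient matrix as $\left[\begin{smallmatrix}z_0&y^T\\x&Z_1\end{smallmatrix}\right]$ with a scalar $z_0$. For small $r$, the Schur complement $Z=Z_1-xy^T/z_0$ satisfies $\|Z-Z_1\|_\F=O(r^2)$, and the entropy of either marginal of $\Phi$ is $(1+O(r))\,\calS(Z)$. The implied constants are absolute.
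\end{lemma}
\begin{proof}
The first claim holds because $\|x\|,\|y\|,|z_0-1|\le r$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the squared singular values of the coefficient matrix. Then $p=1-\lambda_1\le r^2$ and $-\lambda_1\ln\lambda_1=(1+O(p))\,p$. Since $p=\sum_{j\ge2}\lambda_j$, the entropy is $(1+O(r^2))\sum_{j\ge2}\eta(\lambda_j)$. In the factorization
\[
\begin{bmatrix}z_0&y^T\\x&Z_1\end{bmatrix}
=\begin{bmatrix}1&0\\x/z_0&I\end{bmatrix}
\begin{bmatrix}z_0&0\\0&Z\end{bmatrix}
\begin{bmatrix}1&y^T/z_0\\0&I\end{bmatrix},
\]
all singular values of the outer factors are $1+O(r)$, and $|z_0|>\|Z\|$. Hence $\lambda_{j+1}=(1+O(r))\,\sigma_j(Z)^2$. Finally, $\eta(cs)=c\,\eta(s)-cs\ln c$ and $\eta(s)\ge s$ on $[0,1]$. A relative change $O(r)$ of the argument thus changes $\eta$ by a relative amount $O(r)$.
\end{proof}

\subsection{Second-order expansion}

With these preparations, we can minimize over all purifications.

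\begin{theorem}[Dilute limit]\label{thm:dilute}
If $\rho_\eps$ is dilute with data $(D,H)$, then
\[
E_P(\rho_\eps)=\eps\,\big(L\tr D+m(D,H)+o(1)\big)\qquad\text{as }\eps\to0 .
\]
\end{theorem}
\begin{proof}
After enlarging $A'$ if necessary, every purification has the form $\Phi=(I\otimes V)\psi_\eps$ with an isometry $V:C\to A'\otimes B'$. We regard $\Phi$ as a matrix with rows indexed by $AA'$ and columns by $BB'$. Since $X$ and $Y$ are real, the complex conjugations that arise in this identification change none of the traces or spectra below. All implied constants are independent of $V$, $A'$ and $B'$.

\emph{Upper bound.} Let $P$ attain the minimum in~\eqref{eq:m}. Set
\[
V\ket0=\ket{00},\qquad V\ket i=P\ket i\otimes\ket0+\ket0\otimes P^\perp\ket i\quad(1\le i\le N),
\]
and extend $V$ to a fixed isometry on $C$. Lemma~\ref{lem:schur} applies with $r=O(\sqrt\eps)$. Only two terms of order $\sqrt\eps$ are orthogonal to $\ket{00}$ on both $AA'$ and $BB'$, namely
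\[
\sqrt\eps\sum_iX^{1/2}\ket i_A\otimes P^\perp\ket i_{B'}\qquad\text{and}\qquad
\sqrt\eps\sum_iP\ket i_{A'}\otimes Y^{1/2}\ket i_B ,
\]
where the systems not shown are in the state $\ket0$. They occupy disjoint rows and disjoint columns. Hence $Z/\sqrt\eps$ is within $O(\sqrt\eps)$ of a matrix whose nonzero squared singular values are the eigenvalues of $P^\perp XP^\perp+PYP$. The latter matrix has trace $\tr D+\tr(HP)/L$ and tends to $D_P$. By~\eqref{eq:scaling} and $L\sqrt\eps\to0$,
\[
S(\Phi_{AA'})=\eps\,\big(L\tr D+f(P)+o(1)\big).
\]

\emph{Lower bound.} Choose $V$ with $S(\Phi_{AA'})\le E_P(\rho_\eps)+\eps^2$. This is $O(\eps L)$ by the upper bound. Let $1-p$ be the largest eigenvalue of $\Phi_{AA'}$. The entropy is at least $-\ln(1-p)$, so $p\to0$. It is also at least $p\ln(1/p)$, so $p=O(\eps)$.

Thus $\Phi$ is within $O(\sqrt\eps)$ of a product vector across $AA':BB'$. By~\eqref{eq:dilute}, it is also within $O(\sqrt\eps)$ of $\ket{00}_{AB}\otimes V\ket0$. Applying $\bra{00}_{AB}$ shows that $V\ket0$ is within $O(\sqrt\eps)$ of a unit product vector, which we name $\ket0_{A'}\otimes\ket0_{B'}$. Lemma~\ref{lem:schur} now gives a matrix $Z$ with
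\begin{equation}\label{eq:SZ}
\|Z\|_\F=O(\sqrt\eps),\qquad S(\Phi_{AA'})=\calS(Z)+o(\eps).
\end{equation}

For $1\le i\le N$, decompose
\[
V\ket i=c_i\ket{00}+\xi_i\otimes\ket0+\ket0\otimes\xi_i'+\xi_i'',
\]
where $\xi_i\perp\ket0$, $\xi_i'\perp\ket0$ and $\xi_i''\in\ket0^\perp\otimes\ket0^\perp$. Since $V\ket i\perp V\ket0$, we have $c_i=O(\sqrt\eps)$. The Gram matrices $E$, $F$ and $G$ of the families $(\xi_i)$, $(\xi_i')$ and $(\xi_i'')$ therefore satisfy
\begin{equation}\label{eq:EFG}
E+F+G=I+O(\eps).
\end{equation}

Apply Lemma~\ref{lem:blocks}(i), with $\Pi$ projecting $A$ onto $\ket0^\perp$ and $\Pi'$ projecting $B$ onto $\ket0^\perp$. In the block $\Pi Z\Pi'^\perp$, the system $B$ is in the state $\ket0$ and $B'$ is orthogonal to $\ket0$. This block represents the vector
\[
\sqrt\eps\sum_iX^{1/2}\ket i_A\otimes\big(\ket0\otimes\xi_i'+\xi_i''\big)_{A'B'}+O(\eps).
\]
Split its rows according to whether $A'$ is in the state $\ket0$ or orthogonal to it. The first part has at most $\dim A$ rows. Up to $O(\eps^{3/2})$ and padding by zeros, its squared singular values are the eigenvalues of $\eps X^{1/2}FX^{1/2}$. The second part has squared Frobenius norm $\eps\tr(XG)+O(\eps^{3/2})$. Lemma~\ref{lem:blocks}(ii), with $t$ a constant multiple of $\eps$, and~\eqref{eq:scaling} give
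\[
\eps^{-1}\calS(\Pi Z\Pi'^\perp)\ge L\tr(XF)+\tr\eta(D^{1/2}FD^{1/2})+(L-O(1))\tr(XG)-o(1).
\]
Exchanging the two parties and using $Y\to D$, we also get
\[
\eps^{-1}\calS(\Pi^\perp Z\Pi')\ge L\tr(YE)+\tr\eta(D^{1/2}ED^{1/2})+(L-O(1))\tr(YG)-o(1).
\]
We add these inequalities and use~\eqref{eq:SZ}, \eqref{eq:EFG} and $|\tr(HG)|=O(\tr(DG))$. The result is
\begin{equation}\label{eq:lower}
\eps^{-1}S(\Phi_{AA'})\ge L\tr D+\varphi(E,F)+(L-O(1))\tr(DG)-o(1),
\end{equation}
where
\[
\varphi(E,F)=\tr(HE)+\tr\eta(D^{1/2}ED^{1/2})+\tr\eta(D^{1/2}FD^{1/2}).
\]

The function $\varphi$ is bounded and uniformly continuous on $0\preceq E,F\preceq I$. Comparing~\eqref{eq:lower} with the upper bound gives $\tr(DG)=O(1/L)$. Hence $G\to0$ and $\varphi(E,F)=\varphi(E,I-E)+o(1)$. The term with $G$ in~\eqref{eq:lower} is nonnegative for small $\eps$ and can be dropped. Finally, $E\mapsto\varphi(E,I-E)$ is concave, so its minimum over $0\preceq E\preceq I$ is attained at an extreme point, that is, at a projection $P$. There it equals $f(P)$, because $D^{1/2}PD^{1/2}$ and $PDP$ have the same eigenvalues, and likewise for $P^\perp$.
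\end{proof}

\section{Nonadditivity}\label{sec:nonadd}

Fix an interaction on $n$ sites and a number $0<\delta\le1/(10n\kappa)$. Let $\rho_\eps$ be the separable state~\eqref{eq:state} on $\C^{n+1}\otimes\C^{n+1}$ built from the data~\eqref{eq:data}. Theorems~\ref{thm:min} and~\ref{thm:dilute}, together with Proposition~\ref{prop:states}, show that for fixed $k$ and $q$,
\begin{equation}\label{eq:compare}
\liminf_{\eps\to0}\ \frac{1}{\eps\delta^4}\Big(\frac1kE_P(\rho_\eps^{\otimes k})-\frac1qE_P(\rho_\eps^{\otimes q})\Big)\ \ge\ e_k-e_q-10n^2\kappa^3\delta .
\end{equation}
It remains to find interactions whose ground energy depends on the dimension. We take $w_{ij}=2$ and $v_i=1-2x$ for a real number $x$, which gives
\begin{equation}\label{eq:square}
\calE(Q)=\tau\big((Q_1+\dots+Q_n-xI)^2\big)-x^2 .
\end{equation}

\subsection{Two copies}

Three bits cannot sum to $3/2$, but three projections in the plane can.

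\begin{theorem}[Nonadditivity]\label{thm:two}
Let $\delta=10^{-5}$, and let $\rho_\eps$ be the separable state~\eqref{eq:state} on $\C^4\otimes\C^4$ with
\[
D=\diag(1+\delta,\,1+2\delta,\,1+3\delta),\qquad
H=\delta^3\begin{bmatrix}0&1&2\\1&0&1\\2&1&0\end{bmatrix}.
\]
Then, for all sufficiently small $\eps>0$,
\[
E_P(\rho_\eps\otimes\rho_\eps)\le2E_P(\rho_\eps)-\tfrac13\,\eps\delta^4 .
\]
\end{theorem}
\begin{proof}
Take $n=3$ and $x=\frac32$ in~\eqref{eq:square}. Then $u_i=0$ and $\kappa=4$, and~\eqref{eq:data} gives the stated matrices. For $k=1$, the sum $Q_1+Q_2+Q_3$ is an integer, so $e_1=\frac14-x^2$. For $k=2$, the projections onto three lines at mutual angles $\pi/3$ in $\mathbb R^2$ sum to $\frac32I$, so $e_2=-x^2$. The right-hand side of~\eqref{eq:compare} with $k=1$ and $q=2$ is therefore $0.25-0.0576>\frac16$.
\end{proof}

\subsection{Arbitrarily many copies}

With one more site, any dimension can be forced. The following fact is contained in~\cite{KRS}; we include its short proof.

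\begin{lemma}\label{lem:four}
For every $q\ge2$, there are four projections on $\C^q$ with sum $(2-1/q)I$.
\end{lemma}
\begin{proof}
For $0\le t\le2$, the matrix $\diag(t,2-t)$ is the sum of the projections onto the two vectors $(\sqrt{t/2},\pm\sqrt{1-t/2})$. Hence a diagonal matrix is a sum of two projections if its entries can be arranged into pairs $(t,2-t)$ and single entries $0$ or $1$.

Define $\lambda_1,\dots,\lambda_q$ by $\lambda_{2j+1}=2j/q$ and $\lambda_{2j}=2-2j/q$, and put $\mu_l=2-1/q-\lambda_l$. All these numbers lie in $[0,2]$, and
\[
\lambda_{2j}+\lambda_{2j+1}=2,\qquad \mu_{2j-1}+\mu_{2j}=2 .
\]
The unpaired entries are $\lambda_1=0$, together with $\lambda_q=1$ if $q$ is even and $\mu_q=1$ if $q$ is odd. So both $\diag(\lambda_l)$ and $\diag(\mu_l)$ are sums of two projections.
\end{proof}

\begin{theorem}[Unbounded regularization]\label{thm:many}
For every $q\ge2$, there is a separable state $\rho$ on $\C^5\otimes\C^5$ such that
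\[
E_P^\infty(\rho)\le\frac1qE_P(\rho^{\otimes q})<\frac1kE_P(\rho^{\otimes k})\qquad\text{for all }1\le k<q .
\]
\end{theorem}
\begin{proof}
Take $n=4$ and $x=2-1/q$ in~\eqref{eq:square}. Lemma~\ref{lem:four} gives $e_q=-x^2$. Let $k<q$. The trace of $Q_1+\dots+Q_4$ is an integer, whereas $kx=2k-k/q$ has distance at least $1/q$ from the integers. By the Cauchy--Schwarz inequality,
\[
\calE(Q)+x^2\ge\big(\tau(Q_1+\dots+Q_4)-x\big)^2\ge(kq)^{-2}>q^{-4}.
\]
Choose $\delta$ with $10n^2\kappa^3\delta<q^{-4}$. The right-hand side of~\eqref{eq:compare} is then positive for each of the finitely many $k<q$, and we take $\rho=\rho_\eps$ with $\eps$ small enough.
\end{proof}

\begin{remark}
Since $E_P$ is continuous~\cite{THLD}, the strict inequalities just obtained persist on open sets of states. In particular, they hold for some separable states of full rank.
\end{remark}

\section{Gaussian purifications}\label{sec:gauss}

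For a bipartite bosonic Gaussian state $\gamma$, let $E_P^G(\gamma)$ be the infimum of $S(\Phi_{AA'})$ over Gaussian purifications with any finite number of ancillary modes. For a given purification with $M$ ancillary modes, a subsystem $A'$ of $M'$ modes is specified by a point of the symplectic Stiefel manifold $\mathrm{Sp}(2M',2M)$. This is therefore an optimization problem of the type treated in~\cite{GSS}. As in~\eqref{eq:reg}, we put
\[
E_P^{G,\infty}(\gamma)=\lim_{k\to\infty}\frac1kE_P^G(\gamma^{\otimes k})=\inf_{k\ge1}\frac1kE_P^G(\gamma^{\otimes k}).
\]

\subsection{Uniform expansion}

Let $W_A$ and $W_B$ be real $N\times N$ matrices such that $W=\left[\begin{smallmatrix}W_A\\W_B\end{smallmatrix}\right]$ has full column rank and $\|W\|\le2$. In this section,
\[
X=W_A^TW_A,\qquad Y=W_B^TW_B .
\]
Let $A$ and $B$ have $N$ modes each, with annihilation operators collected in the column $\bm a=(a;b)$. We denote by $\gamma_{\eps,W}$ the centered Gaussian state with
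\begin{equation}\label{eq:gaussian}
\langle\bm a_i^\dagger\bm a_j\rangle=\eps\,(WW^T)_{ij},\qquad \langle\bm a_i\bm a_j\rangle=0 .
\end{equation}
Its covariance matrix is $I+2\eps WW^T$ on the positions and on the momenta, with no correlations between the two. It is a mixture of coherent states and hence separable. For these states the error in the dilute limit is proportional to the number of modes.

\begin{proposition}\label{prop:gauss}
There are absolute constants $c_0,\eps_0>0$ such that, for all $N$, all $W$ as above and $0<\eps\le\eps_0$,
\[
\Big|E_P^G(\gamma_{\eps,W})-\min_{P\in\Gr(N)}\tr\eta\big(\eps P^\perp XP^\perp+\eps PYP\big)\Big|\le c_0N\eps^{3/2}L .
\]
\end{proposition}

Appendix~\ref{app} contains the proof. Combining it with Theorem~\ref{thm:min}, we obtain a single state that encodes the ground energies in all dimensions.

\begin{lemma}\label{lem:encode}
From an interaction on $n$ sites with rational coefficients and a rational $\theta>0$, one can compute rational $\delta$, $\eps$ and $W$ such that $\gamma=\gamma_{\eps,W}$ has $n+n$ modes and, with $D$ as in~\eqref{eq:data},
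\[
\Big|\frac1kE_P^G(\gamma^{\otimes k})-\eps\big(L\tr D+\tr\eta(D)\big)-\eps\delta^4e_k\Big|\le\eps\delta^4\theta\qquad\text{for all }k\ge1 .
\]
\end{lemma}
\begin{proof}
Choose a rational $0<\delta\le1/(10n\kappa)$ with $5n^2\kappa^3\delta\le\theta/2$, and let $D,H$ be as in~\eqref{eq:data}. Next choose a rational $0<\eps\le\min(\eps_0,\frac1{10})$ with
\begin{equation}\label{eq:choice}
n\big(c_0\sqrt\eps L+\eps L+\eps+\|H\|/L\big)\le\delta^4\theta/2 .
\end{equation}
Finally choose rational $W_A,W_B$ with $\|X-D\|\le\eps$ and $\|Y-D-H/L\|\le\eps$. The spectra of $X$ and $Y$ then lie in $[\frac12,2]$, so $W$ is admissible.

The state $\gamma^{\otimes k}$ corresponds to $W_A\otimes I_k$ and $W_B\otimes I_k$. By~\eqref{eq:scaling}, the cost in Proposition~\ref{prop:gauss} is $\eps$ times
\[
L\tr R+\tr\eta(R),\qquad R=P^\perp(X\otimes I_k)P^\perp+P(Y\otimes I_k)P .
\]
Let $f$ be the cost~\eqref{eq:m} for $(D\otimes I_k,H\otimes I_k)$. Since $|\eta'|\le1$ on $[\frac12,2]$, Weyl's inequalities show that the last expression differs from $kL\tr D+f(P)$ by at most $nk(\eps L+\eps+\|H\|/L)$. Proposition~\ref{prop:gauss} with $N=nk$, Theorem~\ref{thm:min} and~\eqref{eq:choice} give the claim.
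\end{proof}

In particular, the interaction of Theorem~\ref{thm:two} with $\theta<\frac18$ shows that $E_P^G$ is not additive on two copies of a state with $3+3$ modes.

\subsection{Uncomputability}

A \emph{nonlocal game} has a finite set of questions, a finite set of $t$ answers, a rational probability distribution $\mu(x,y)$ on pairs of questions, and a set $\mathcal R$ of rejected tuples $(x,y,a,b)$. We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen~\cite{JNVWY} in the following form; see also~\cite{MNY}. There is a computable map from Turing machines to nonlocal games with two properties.
\begin{enumerate}
\item[(a)] If the machine halts, then for some $k$ there are $Q_{xa}\in\Gr(k)$ with $\sum_aQ_{xa}=I$ for all $x$ and $\sum_{\mathcal R}\mu(x,y)\,\tau(Q_{xa}Q_{yb})=0$.
\item[(b)] If it does not halt, then every finite-dimensional entangled strategy is rejected with probability at least $\frac12$.
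\end{enumerate}

\begin{theorem}[Uncomputability]\label{thm:gauss}
There is no algorithm that, given the rational covariance matrix of a separable Gaussian state $\gamma$ and a positive rational tolerance, computes $E_P^{G,\infty}(\gamma)$ within that tolerance.
\end{theorem}
\begin{proof}
Given a machine and its game, take one site for each pair $(x,a)$ and put
\[
\ell(Q)=\sum_{\mathcal R}\mu(x,y)\,\tau(Q_{xa}Q_{yb})+\sum_x\tau\big((I-R_x)^2\big),\qquad R_x=\sum_aQ_{xa}.
\]
Expanding the squares shows that $\ell$ is, up to a known additive constant, an energy of the form~\eqref{eq:energy} with rational coefficients and $w_{ij}\ge0$. Moreover $\ell\ge0$. If the machine halts, then $\ell$ vanishes in some dimension by~(a).

Suppose that the machine does not halt, and let $\ell=\ell(Q)\le1$ for some projections $Q_{xa}$. Write $\|R\|_\tau^2=\tau(R^*R)$, so that $\|I-R_x\|_\tau\le\sqrt\ell$. Using functional calculus, set
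\[
T_x=\max(R_x,1)^{-1/2},\qquad \tilde Q_{xa}=T_xQ_{xa}T_x .
\]
Then $\sum_a\tilde Q_{xa}=\min(R_x,1)\preceq I$, and the remainder $I-\sum_a\tilde Q_{xa}$ has normalized trace at most $\sqrt\ell$. Since $1-s^{-1/2}\le(s-1)/2$ for $s\ge1$, we also have
\[
\|\tilde Q_{xa}-Q_{xa}\|_\tau\le2\|I-T_x\|_\tau\le\sqrt\ell .
\]
Let the players share a maximally entangled state of dimension $k$. They measure with the operators $\tilde Q_{xa}$ and $\tilde Q_{yb}^T$, and answer arbitrarily on the remainder. This strategy is rejected with probability at most
\[
2\sqrt\ell+\sum_{\mathcal R}\mu(x,y)\,\tau(\tilde Q_{xa}\tilde Q_{yb})\le2\sqrt\ell+\ell+2t^2\sqrt\ell\le5t^2\sqrt\ell .
\]
By~(b), $\ell\ge1/(100t^4)$ in every dimension.

Now apply Lemma~\ref{lem:encode} with $\theta=1/(500t^4)$ and take the infimum over $k$. An approximation of $E_P^{G,\infty}(\gamma)$ within $\eps\delta^4\theta$ determines the infimum of $\ell$ over all dimensions within $2\theta$. This infimum is $0$ if the machine halts and at least $5\theta$ otherwise. The algorithm would thus decide the halting problem.
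\end{proof}

\section{Conclusion}\label{sec:concl}

Near a pure product state, the entanglement of purification is a minimization over projections. For the states constructed here, one Newton step in the Hessian metric solves this problem to leading order. The step produces an energy on $n$ projections whose size is the number of copies. We deduced that $E_P$ fails to be additive on two copies of a separable state, that its regularization cannot be truncated in dimension $5\times5$, and that the regularized Gaussian quantity is uncomputable.

The results have limitations. The violations are extremely small, and we have not tried to optimize them. The state in Theorem~\ref{thm:many} depends on $q$, so we do not exhibit one state for which the infimum in~\eqref{eq:reg} is never attained. The error in Theorem~\ref{thm:dilute} is not uniform in the number of copies, and for this reason we do not decide whether $E_P^\infty$ itself is computable. Our examples are also not classical on either side, so they leave open the case relevant to visible compression.

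\appendix
\section{Proof of Proposition~\ref{prop:gauss}}\label{app}

All implied constants in this appendix are absolute, and matrix errors are measured in the operator norm. We use two standard facts. A Gaussian state with symplectic eigenvalues $2n_j+1$ has entropy $\sum_js(n_j)$, where $s(t)=(1+t)\ln(1+t)-t\ln t$. A bipartite pure Gaussian state is, up to local Gaussian unitaries, a product of two-mode squeezed states and vacua~\cite{BR}. We also use the elementary bounds
\begin{equation}\label{eq:elementary}
\eta(t)\le s(t)\le\eta(t)+t^2,\qquad |\eta(t)-\eta(t')|\le\eta(|t-t'|)\qquad(t,t'\in[0,1]).
\end{equation}
For a column of operators, the dagger is applied entrywise.

\emph{Upper bound.} Take $N$ ancillary modes $c$. Let $\Phi$ be the joint vacuum of the annihilation operators $\alpha,\beta$ defined by the Bogoliubov transformation
\[
\bm a=(I+\eps WW^T)^{1/2}\alpha+\sqrt\eps\,W\beta^\dagger,\qquad
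c^\dagger=\sqrt\eps\,W^T\alpha+(I+\eps W^TW)^{1/2}\beta^\dagger .
\]
It satisfies~\eqref{eq:gaussian} and so purifies $\gamma_{\eps,W}$. Given $P=UU^*$ with $U^*U=I$, let $A'$ consist of the modes with creation operators $U^*c^\dagger$, and let $B'$ consist of the other ancillary modes. The column $z=(a;U^*c^\dagger)$ has $\langle z_iz_j\rangle=0$ and $[z_i,z_j^\dagger]=\Sigma_{ij}$ with $\Sigma=\diag(I,-I)$. The matrix $\Gamma_{ij}=\langle z_iz_j^\dagger+z_j^\dagger z_i\rangle$ is
\[
\Gamma=\begin{bmatrix}I+2\eps W_AW_A^T&2\sqrt\eps\,W_AU\\[1mm]
2\sqrt\eps\,U^*W_A^T&I+2\eps U^*(X+Y)U\end{bmatrix}+O(\eps^{3/2}).
\]
The symplectic eigenvalues of $\Phi_{AA'}$ are the moduli of the eigenvalues of $\Sigma\Gamma$. Multiplying out gives
\[
(\Sigma\Gamma)^2=I+4\eps\diag\big(W_AP^\perp W_A^T,\ U^*YU\big)+O(\eps^{3/2}).
\]
Conjugation by $\Gamma^{1/2}=I+O(\sqrt\eps)$ makes the left-hand side Hermitian and preserves this expansion. By Weyl's inequalities, $n_j=\eps\lambda_j+O(\eps^{3/2})$, where the $\lambda_j$ are the eigenvalues of the displayed block-diagonal matrix. There are at most $2N$ of them, and the nonzero ones are those of $P^\perp XP^\perp+PYP$. The upper bound now follows from~\eqref{eq:elementary}.

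\emph{Lower bound.} Let $\Phi$ be a Gaussian purification, which we may take to be centered. By the upper bound, we may assume that $S(\Phi_{AA'})=O(N\eps L)$. After adding vacuum modes, the decomposition of~\cite{BR} provides complete sets of modes
\[
\hat a=\sC\alpha+\sS\beta^\dagger\quad\text{on }AA',\qquad
\hat b=\sC\beta+\sS\alpha^\dagger\quad\text{on }BB'.
\]
Here $\alpha$ and $\beta$ annihilate $\Phi$, $\sS=\diag(\sqrt{n_j})$, $\sC=\diag(\sqrt{1+n_j})$, and $S(\Phi_{AA'})=\sum_js(n_j)$. Write $a=x\hat a+x'\hat a^\dagger$ and $b=y\hat b+y'\hat b^\dagger$ with complex matrices $x,x',y,y'$. The coefficients of $(\alpha^\dagger;\beta^\dagger)$ in $\bm a$ form the matrix
\[
R=\begin{bmatrix}x'\sC&x\sS\\y\sS&y'\sC\end{bmatrix}.
\]
By~\eqref{eq:gaussian}, $RR^*=\eps WW^T$. Since $W$ is injective, $R=\sqrt\eps\,W[U_1\ U_2]$ with $U_1U_1^*+U_2U_2^*=I$. Setting $E=U_1U_1^*$, we get $0\preceq E\preceq I$ and
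\begin{equation}\label{eq:Omega}
\Omega_A:=x\sS^2x^*=\eps W_A(I-E)W_A^T,\qquad \Omega_B:=y\sS^2y^*=\eps W_BEW_B^T .
\end{equation}
Each block of $R$ has norm at most $2\sqrt\eps$. The commutation relations therefore give $xx^*=I+x'x'^*=I+O(\eps)$, and likewise $yy^*=I+O(\eps)$. The condition $\langle a_ib_j\rangle=0$, together with $\sS\preceq\sC$, gives
\begin{equation}\label{eq:orth}
x\sC\sS y^T=-x'\sS\sC y'^T=O(\eps).
\end{equation}

Let $Z$ arise from $\sS$ by setting to zero the entries with $n_j>\sqrt\eps$, and let $r$ be the number of these entries. Each of them contributes at least $s(\sqrt\eps)\ge\sqrt\eps L/2$ to the entropy, so $r=O(N\sqrt\eps)$. In the identity
\begin{equation}\label{eq:corner}
xZy^T=x\sC\sS y^T-xZ(\sC-I)y^T-x\sC(\sS-Z)y^T,
\end{equation}
the first term on the right is $O(\eps)$ by~\eqref{eq:orth}. So is the second, because $\|x\sS\|\le2\sqrt\eps$ and $\sqrt{1+n_j}-1\le\sqrt\eps/2$ on the retained entries. The third term has rank at most $r$.

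Put $\hat x=(xx^*)^{-1/2}x$ and $\hat y=(yy^*)^{-1/2}y$, and define the projections $\Pi=\hat x^*\hat x$ and $\Pi'=(\hat y^*\hat y)^T$. Since $\|Z\|\le\eps^{1/4}$, Lemma~\ref{lem:blocks}(i) and~\eqref{eq:elementary} yield
\[
S(\Phi_{AA'})\ge\calS(Z)\ge\calS(\Pi Z\Pi'^\perp)+\calS(\Pi^\perp Z\Pi').
\]
The first term on the right equals $\tr\eta(\Omega)$ for the positive semidefinite $N\times N$ matrix
\[
\Omega=\hat xZ^2\hat x^*-(\hat xZ\hat y^T)(\hat xZ\hat y^T)^* .
\]
By~\eqref{eq:Omega} and~\eqref{eq:corner}, $\Omega-\Omega_A$ is the sum of a Hermitian matrix of norm $O(\eps^2)$ and one of rank at most $3r$. Weyl's inequalities give $\lambda_j(\Omega)\ge\lambda_{j+3r}(\Omega_A)-O(\eps^2)$ for the decreasingly ordered eigenvalues. As $\|\Omega_A\|\le4\eps$, we conclude from~\eqref{eq:elementary} that
\[
\tr\eta(\Omega)\ge\tr\eta(\Omega_A)-3r\,\eta(4\eps)-O(N\eps^2L)=\tr\eta(\Omega_A)-O(N\eps^{3/2}L).
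\]
Transposing and exchanging $x$ with $y$ gives the same bound for $\calS(\Pi^\perp Z\Pi')$ in terms of $\Omega_B$. Hence
\[
S(\Phi_{AA'})\ge\tr\eta\big(\eps W_A(I-E)W_A^T\big)+\tr\eta\big(\eps W_BEW_B^T\big)-O(N\eps^{3/2}L).
\]
The sum of the two traces is concave in $E$, so it is minimized at a projection $P$. There it equals $\tr\eta(\eps P^\perp XP^\perp+\eps PYP)$. \qed

\begin{thebibliography}{99}\small

\bibitem{And} P.~W. Anderson. New approach to the theory of superexchange interactions. Phys. Rev. 115, 2--13 (1959).

\bibitem{Bha} R.~Bhatia. Matrix Analysis. Springer, New York (1997).

\bibitem{BTU} A.~Bhattacharyya, T.~Takayanagi, K.~Umemoto. Entanglement of purification in free scalar field theories. J. High Energy Phys. 2018(4), 132 (2018).

\bibitem{BR} A.~Botero, B.~Reznik. Modewise entanglement of Gaussian states. Phys. Rev. A 67, 052311 (2003).

\bibitem{ChW} J.~Chen, A.~Winter. Non-additivity of the entanglement of purification (beyond reasonable doubt). arXiv:1206.1307 (2012).

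\bibitem{CW05} M.~Christandl, A.~Winter. Uncertainty, monogamy, and locking of quantum correlations. IEEE Trans. Inf. Theory 51, 3159--3165 (2005).

\bibitem{CEMOPS} T.~Cubitt, D.~Elkouss, W.~Matthews, M.~Ozols, D.~P\'erez-Garc\'ia, S.~Strelchuk. Unbounded number of channel uses may be required to detect quantum capacity. Nat. Commun. 6, 6739 (2015).

\bibitem{DPP} K.~Dykema, V.~I. Paulsen, J.~Prakash. Non-closure of the set of quantum correlations via graphs. Commun. Math. Phys. 365, 1125--1142 (2019).

\bibitem{ES} D.~Elkouss, S.~Strelchuk. Superadditivity of private information for any number of uses of the channel. Phys. Rev. Lett. 115, 040501 (2015).

\bibitem{GSS} B.~Gao, N.~T. Son, T.~Stykel. Symplectic Stiefel manifold: tractable metrics, second-order geometry and Newton's methods. arXiv:2406.14299 (2024).

\bibitem{GA} Y.~Gao, G.~Adesso. Entanglement cost and classical capacity of multimode Gaussian states and channels. arXiv:2611.22915 (2026).

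\bibitem{Has} M.~B. Hastings. Superadditivity of communication capacity using entangled inputs. Nat. Phys. 5, 255--257 (2009).

\bibitem{Hay} M.~Hayashi. Optimal visible compression rate for mixed states is determined by entanglement of purification. Phys. Rev. A 73, 060301 (2006).

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. Commun. ACM 64(11), 131--138 (2021). Full version: arXiv:2001.04383.

\bibitem{KRS} S.~A. Kruglyak, V.~I. Rabanovich, Yu.~S. Samoilenko. On sums of projections. Funct. Anal. Appl. 36, 182--195 (2002).

\bibitem{MS} B.~Mishra, R.~Sepulchre. Riemannian preconditioning. SIAM J. Optim. 26, 635--660 (2016).

\bibitem{MNY} H.~Mousavi, S.~S. Nezhadi, H.~Yuen. Nonlocal games, compression theorems, and the arithmetical hierarchy. In: Proc. 54th ACM Symposium on Theory of Computing (2022).

\bibitem{NDHZS} P.~Nguyen, T.~Devakul, M.~G. Halbasch, M.~P. Zaletel, B.~Swingle. Entanglement of purification: from spin chains to holography. J. High Energy Phys. 2018(1), 98 (2018).

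\bibitem{Sid} V.~Siddhu. Entropic singularities give rise to quantum transmission. Nat. Commun. 12, 5750 (2021).

\bibitem{THLD} B.~M. Terhal, M.~Horodecki, D.~W. Leung, D.~P. DiVincenzo. The entanglement of purification. J. Math. Phys. 43, 4286--4298 (2002).

\bibitem{UT} K.~Umemoto, T.~Takayanagi. Entanglement of purification through holographic duality. Nat. Phys. 14, 573--577 (2018).

\bibitem{WJEH} B.~Windt, A.~Jahn, J.~Eisert, L.~Hackl. Local optimization on pure Gaussian state manifolds. SciPost Phys. 10, 066 (2021).

\end{thebibliography}
\end{document}
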